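\documentclass[10pt]{article}
\usepackage{amssymb,amsthm,amsmath,fullpage,hyperref}

\DeclareMathOperator{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\D}{\mathcal{D}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sN}{\mathsf{N}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Adaptive Enflo type is equivalent to martingale type,\\ and Markov type is not}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A bi-Lipschitz invariant of metric spaces, called {\em adaptive Enflo type}, is
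shown to characterize the Banach spaces that admit an equivalent $p$-uniformly
smooth norm. Ball's Markov type does not characterize them: for every $p>1$ we
construct a Banach space of Markov type $2$ with no such norm. We also construct,
for every $p>1$, a uniformly convex space of Rademacher type $2$ that fails Markov
type $p$.
\end{abstract}

\section{Introduction}

Let $V$ be the set of finite words in the letters $\pm1$, viewed as a rooted binary
tree, and let $V_n$ be the set of words of length less than $n$. For
$\e\in\{-1,1\}^n$ write $\e|j=(\e_1,\ldots,\e_j)$. A Banach space $X$ has
{\em martingale type} $p\in(1,2]$ if there is $T<\infty$ such that for all $n$ and
all $\{y_v\}_{v\in V_n}\subseteq X$,
\begin{equation}\label{eq:mtype}
\E_\e\Bigl\|\sum_{j=1}^n\e_jy_{\e|j-1}\Bigr\|^p\le T^p\sum_{j=1}^n\E_\e\|y_{\e|j-1}\|^p ,
\end{equation}
where $\e$ is uniformly distributed. Let $\mathfrak m_p(X)$ be the least such $T$.
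If we only allow vectors $y_v$ that depend on the length of $v$ alone, we get the
definition of Rademacher type $p$. Pisier~\cite{Pis75} proved that $X$ has
martingale type $p$ if and only if it has an equivalent norm that is
$p$-uniformly smooth, i.e., whose modulus of smoothness is $O(t^p)$. He also proved
that this happens for some $p>1$ exactly when $X$ is superreflexive.

The Ribe program~\cite{Ribe76,Bou86} asks for descriptions of such local properties
that refer only to distances. For Rademacher type, after the work
of~\cite{Enf78,BMW86}, one was found by Mendel and Naor~\cite{MN07}, who called it
scaled Enflo type. Ivanisvili, van Handel and Volberg~\cite{IVV20} later showed that
Enflo's original inequality on the discrete cube is also equivalent to Rademacher
type. Metric characterizations are known as well for cotype~\cite{MN08}, for
superreflexivity~\cite{Bou86}, and for uniform convexity of a given power
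type~\cite{LNP09,MN13}. The case of uniform smoothness of a given power type is
recorded as an open problem in Naor's survey~\cite{Nao12}, and to our knowledge it
has remained open.

The natural candidate has been an invariant of Ball~\cite{Ball92}. A metric space
$(\M,d_\M)$ has {\em Markov type} $p$ if there is $M<\infty$ such that for every
stationary reversible Markov chain $\{Z_s\}_{s\ge0}$ on a finite set $\Omega$, every
$f:\Omega\to\M$ and every $t\in\mathbb N$,
\begin{equation}\label{eq:markov}
\E d_\M(f(Z_t),f(Z_0))^p\le M^p\,t\,\E d_\M(f(Z_1),f(Z_0))^p .
\end{equation}
For Banach spaces,
\begin{equation}\label{eq:chain}
\text{martingale type }p\ \Longrightarrow\ \text{Markov type }p\ \Longrightarrow\
\text{Rademacher type }p .
\end{equation}
The first implication is the theorem of Naor, Peres, Schramm and
Sheffield~\cite{NPSS06}, and for the second see~\cite{Ball92,NS02}. A recent
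preprint of OpenAI~\cite{OAI26} proves a qualitative converse to the first
implication: Markov type $p>1$ forces superreflexivity, and hence martingale type
$r$ for some unspecified $r>1$.

We solve the characterization problem using a different invariant, and we show that
Markov type, even Markov type $2$, implies no prescribed power type of smoothness.
Like Enflo's inequality, the new invariant compares diagonals with edges. Its domain
is a grid whose coordinates are indexed by a tree, and each diagonal follows one
branch of the tree. Write $[m]=\{1,\ldots,m\}$, and let $\{e_v\}$ be the coordinate
vectors.

\begin{definition}[Adaptive Enflo type]\label{def:adaptive}
Fix a metric space $(\M,d_\M)$ and $p>0$. For $f:[m]^{V_n}\to\M$ and $z\in\Z^{V_n}$
put
$$
\D_f(z)=\sum_{x:\ x,\,x+z\in[m]^{V_n}}d_\M(f(x+z),f(x))^p .
$$
Then $\M$ has {\em adaptive Enflo type} $p$ if there is $\alpha<\infty$ such that for
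all $m,n$ and all such $f$,
\begin{equation}\label{eq:adaptive}
\E_\e\D_f\Bigl(\sum_{j=1}^n\e_je_{\e|j-1}\Bigr)\le\alpha^p\sum_{j=1}^n\E_\e\D_f(e_{\e|j-1}).
\end{equation}
We write $\alpha_p(\M)$ for the least such $\alpha$.
\end{definition}

\begin{theorem}\label{thm:char}
For $p\in(1,2]$, a Banach space $X$ admits an equivalent $p$-uniformly smooth norm if
and only if it has adaptive Enflo type $p$. In fact,
$\alpha_p(X)=\mathfrak m_p(X)$.
\end{theorem}

\begin{theorem}\label{thm:markov}
For every $p\in(1,2]$ there is a Banach space that has Markov type $2$ and admits no
equivalent $p$-uniformly smooth norm.
\end{theorem}

By~\cite{OAI26}, no single space can serve for all $p>1$ in
Theorem~\ref{thm:markov}. It also follows from~\cite{OAI26} that James' nonreflexive
space of type $2$~\cite{Jam78} has no nontrivial Markov type. In view of
Theorem~\ref{thm:markov} one might therefore guess that Markov type is just
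Rademacher type together with superreflexivity. This is false too.

\begin{theorem}\label{thm:rad}
For every $p\in(1,2]$ there is a uniformly convex Banach space that has Rademacher
type $2$ and does not have Markov type $p$.
\end{theorem}

Thus, among superreflexive spaces, neither implication in~\eqref{eq:chain} can be
reversed, even at the cost of passing from the exponent $2$ to a prescribed exponent
$p>1$.

Once the definition is in hand, Theorem~\ref{thm:char} has a short proof. Most of the
work goes into Theorem~\ref{thm:markov}. The argument of~\cite{NPSS06} splits the
chain into two vector-valued martingales, and our space is built so that martingales
in it behave badly. We use that splitting only for real-valued functions, and
otherwise rely on the potential theory of the chain. The space is a weighted
multiscale relative of the James tree space~\cite{Jam74}. Earlier examples separating
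Rademacher type from martingale type appear in~\cite{Jam78,PX87}. That a gap should
exist was suggested by a loose analogy with the gap between private and online
learning; see~\cite{ALMM19}.

Below, $A\lesssim B$ means that $A\le CB$ for a universal constant $C$. In a rooted
tree, $v\preceq w$ means that $v$ lies on the path from the root to $w$, and
$v\prec w$ means that in addition $v\ne w$.

\section{Proof of Theorem~\ref{thm:char}}

By Pisier's theorem it suffices to prove that the two constants are equal. One
inequality comes from linear functions.

\begin{lemma}\label{lem:linear}
$\mathfrak m_p(X)\le\alpha_p(X)$.
\end{lemma}

\begin{proof}
Given $\{y_v\}_{v\in V_n}$, let $f(x)=\sum_vx_vy_v$. If $z\in\{-1,0,1\}^{V_n}$ has $k$
nonzero coordinates, then $\D_f(z)=m^{|V_n|}(1-1/m)^k\|\sum_vz_vy_v\|^p$.
Divide~\eqref{eq:adaptive} by $m^{|V_n|}$ and let $m\to\infty$ to
obtain~\eqref{eq:mtype}.
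\end{proof}

For the other inequality we use an extremal function, as in Pisier's renorming
method~\cite{Pis75}.

\begin{lemma}\label{lem:bellman}
If $T=\mathfrak m_p(X)<\infty$, then there is a convex function $\Psi:X\to[0,\infty)$
with $\Psi(0)=0$ such that for all $x,y\in X$,
$$
\Psi(x)\ge\|x\|^p\qquad\text{and}\qquad\Psi(x+y)+\Psi(x-y)\le2\Psi(x)+2T^p\|y\|^p .
$$
\end{lemma}

\begin{proof}
Let $\Psi(x)$ be the supremum of
$$
\E_\e\Bigl\|x+\sum_{j=1}^n\e_jy_{\e|j-1}\Bigr\|^p-T^p\sum_{j=1}^n\E_\e\|y_{\e|j-1}\|^p
$$
over all $n\ge0$ and $\{y_v\}_{v\in V_n}\subseteq X$. This is a supremum of convex
functions. The choice $n=0$ gives $\Psi(x)\ge\|x\|^p$, and~\eqref{eq:mtype} gives
$\Psi(0)=0$. Given a competitor for $x+y$ and one for $x-y$, pad them with zeros to a
common depth and attach them to a new root labelled $y$. The result is a competitor
for $x$, which proves the second inequality. Its case $x=0$ shows that $\Psi$ is
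finite.
\end{proof}

We now iterate a four-point inequality. This way of bounding diagonals goes back to
Enflo~\cite{Enf69}; for cubes in uniformly smooth spaces see~\cite{KN06}.

\begin{proof}[Proof of Theorem~\ref{thm:char}]
Suppose that $T=\mathfrak m_p(X)<\infty$ and fix $f:[m]^{V_n}\to X$. Define
$\D^\Psi(z)$ like $\D_f(z)$, but with the summand $\Psi(f(x+z)-f(x))$. Suppose that
$z_v=0$, and consider a rectangle $x,\ x+z,\ x+e_v,\ x+z+e_v$ in $[m]^{V_n}$. Put
\begin{align*}
A&=f(x+z)-f(x),& A'&=f(x+z+e_v)-f(x+e_v),\\
B&=f(x+e_v)-f(x),& B'&=f(x+z+e_v)-f(x+z).
\end{align*}
The increments of $f$ along the two diagonals are $\frac{A+A'}2\pm\frac{B+B'}2$. By
Lemma~\ref{lem:bellman} and convexity,
$$
\Psi\bigl(f(x+z+e_v)-f(x)\bigr)+\Psi\bigl(f(x+z)-f(x+e_v)\bigr)
\le\Psi(A)+\Psi(A')+T^p\bigl(\|B\|^p+\|B'\|^p\bigr).
$$
Since $z$ and $e_v$ have disjoint supports, a rectangle lies in the grid as soon as
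one of its diagonals does. Summing over all rectangles in the grid therefore gives
\begin{equation}\label{eq:onestep}
\tfrac12\bigl(\D^\Psi(z+e_v)+\D^\Psi(z-e_v)\bigr)\le\D^\Psi(z)+T^p\D_f(e_v).
\end{equation}
Apply this with $z=\sum_{i<j}\e_ie_{\e|i-1}$ and $v=\e|j-1$, take expectations, and
sum over $j\in\{1,\ldots,n\}$. Since $\D^\Psi(0)=0$ and $\D_f\le\D^\Psi$, we
obtain~\eqref{eq:adaptive} with $\alpha=T$. Together with Lemma~\ref{lem:linear},
this proves the theorem.
\end{proof}

\section{Proof of Theorem~\ref{thm:markov}}

Fix a transition matrix $P$ on a finite set $\Omega$ that is reversible with respect
to a strictly positive probability measure $\pi$. We write $\Prob_x$ and $\E_x$ for
the chain $\{Z_s\}$ started at $x$. For $D\subseteq\Omega$ let
$\tau_D=\min\{s\ge0:Z_s\notin D\}$. Call $D$ a {\em domain} if $\tau_D<\infty$ almost
surely from every starting point. A subset of a domain is a domain.

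We need some standard potential theory (see e.g.~\cite{FOT11}). The Dirichlet form is
$$
\En(f,g)=\frac12\sum_{x,y}\pi(x)P(x,y)(f(x)-f(y))(g(x)-g(y))=\sum_x\pi(x)(f-Pf)(x)g(x),
$$
and $\En(f)=\En(f,f)$. The maximum and the Euclidean norm are $1$-Lipschitz functions
on Euclidean space, so
\begin{equation}\label{eq:lattice}
\En\bigl(\max_if_i\bigr)\le\sum_i\En(f_i)\qquad\text{and}\qquad
\En\Bigl(\bigl(\textstyle\sum_if_i^2\bigr)^{1/2}\Bigr)\le\displaystyle\sum_i\En(f_i).
\end{equation}
For a domain $D$, let $\HH_D$ be the space of real functions that vanish off $D$. On
this space $\En$ is an inner product. A {\em potential on $D$} is a function
$\rho\in\HH_D$ for which $\nu=\rho-P\rho$ is nonnegative on $D$. In this case:
\begin{itemize}
\item $\rho(x)=\E_x\sum_{s<\tau_D}\nu(Z_s)\ge0$;
\item $\E_x\rho(Z_\sigma)\le\rho(x)$ for every stopping time $\sigma\le\tau_D$;
\item $\En(\rho,f)\ge0$ for every nonnegative $f\in\HH_D$.
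\end{itemize}
For $f\in\HH_D$, let $\widehat f$ minimize $\En$ over $\{u\in\HH_D:u\ge f\}$. Then
$\En(\widehat f)\le\En(f)$. Varying one value at a time shows that $\widehat f$ is a
potential on $D$, and that $\widehat f=P\widehat f$ at every point where
$\widehat f>f$.

The {\em excursion measure} $\sN_D$ is the law of the stationary chain, restricted
(without normalization) to the event $\{Z_0\notin D,\ Z_1\in D\}$ and stopped at
$\zeta=\min\{s\ge1:Z_s\notin D\}$. We write $\sN_D[\cdot]$ both for integrals and for
measures of events. This finite measure has the strong Markov property at stopping
times $\sigma\ge1$, and it is invariant under reversal of the path
$(Z_0,\ldots,Z_\zeta)$. Reversibility also gives, for $x\in D$,
\begin{equation}\label{eq:occupation}
\sN_D\Bigl[\sum_{0<s<\zeta}\mathbf 1_{\{Z_s=x\}}\Bigr]=\sum_{s\ge1}\pi(x)\Prob_x(\tau_D=s)=\pi(x).
\end{equation}

For a pseudometric $d$ on $\Omega$, let $d[s,t]=\max_{s\le i,j\le t}d(Z_i,Z_j)$, and
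set
$$
\sA(d)=\max_{D\text{ a domain}}\sN_D\bigl[d[0,\zeta]^2\bigr],\qquad
\sB(d)=\sum_{x,y}\pi(x)P(x,y)d(x,y)^2 .
$$
If $d^2\le\sum_id_i^2$, then $\sA(d)\le\sum_i\sA(d_i)$. In this notation a real
function $g$ stands for the pseudometric $|g(x)-g(y)|$. We will deduce Markov type
$2$ from a bound on $\sA$ in terms of $\sB$. For real functions such a bound follows
from the forward--backward martingale decomposition of Lyons and Zheng~\cite{LZ88},
as in~\cite{NPSS06}.

\begin{lemma}\label{lem:scalar}
For every domain $D$ and every $g:\Omega\to\R$,
$$
\sN_D\bigl[g[0,\zeta]^2\bigr]\le25\sum_{(x,y):\ \{x,y\}\cap D\neq\emptyset}\pi(x)P(x,y)(g(x)-g(y))^2 .
$$
In particular, $\sA(g)\le25\sB(g)=50\En(g)$.
\end{lemma}

\begin{proof}
Let $\Delta_s=g(Z_s)-g(Z_{s-1})$. By~\eqref{eq:occupation}, the sum on the right
equals $S^2:=\sN_D[\sum_{s=1}^\zeta\Delta_s^2]$. Put $h=\mathbf 1_D\cdot(Pg-g)$, and
for $0\le s\le\zeta$ put
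$$
M_s=\sum_{1\le j\le s}\bigl(\Delta_j-h(Z_{j-1})\bigr),\qquad
M_s^*=\sum_{s<j\le\zeta}\bigl(-\Delta_j-h(Z_j)\bigr).
$$
The process $\{M_{s\wedge\zeta}\}_{s\ge1}$ is a martingale. It starts at $\Delta_1$,
and its increments are the conditionally centered $\Delta_j$. By Doob's inequality,
$\max_s|M_s|$ has norm at most $2S$ in $L_2(\sN_D)$. By reversal the same holds for
$\max_s|M^*_s|$, and by Jensen's inequality $\max_s|h(Z_s)|$ has norm at most $S$.
Finally, $2g(Z_s)+h(Z_s)-M_s-M_s^*$ does not depend on $s$, so $g[0,\zeta]$ is at
most the sum of these three maxima.
\end{proof}

\begin{lemma}\label{lem:majorant}
For every domain $D$ and every pseudometric $d$ there is a potential $\rho$ on $D$
such that $\rho(x)\ge\E_xd[0,\tau_D]$ for all $x$, and
$\En(\rho)\le2\sN_D[d[0,\zeta]^2]$.
\end{lemma}

\begin{proof}
Let $f(x)=\E_xd[0,\tau_D]$, $\rho=\widehat f$, $\nu=\rho-P\rho$ and
$J=\sum_{0<s<\zeta}\nu(Z_s)$. By the Markov property and~\eqref{eq:occupation},
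$$
\sN_D[J^2]\le2\sN_D\Bigl[\sum_{0<s<\zeta}\nu(Z_s)\sum_{s\le t<\zeta}\nu(Z_t)\Bigr]
=2\sum_{x\in D}\pi(x)\nu(x)\rho(x)=2\En(\rho).
$$
Since $\rho=f$ at every point of $D$ where $\nu\ne0$,
$$
\En(\rho)=\sum_{x\in D}\pi(x)\nu(x)f(x)=\sN_D\Bigl[\sum_{0<s<\zeta}\nu(Z_s)d[s,\zeta]\Bigr]
\le\sN_D\bigl[J\cdot d[0,\zeta]\bigr].
$$
The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

The next lemma is the key step. The chain leaves a nested sequence of domains one
after another, and pays a cost at each exit. The lemma bounds the expected total cost
along all branches of a tree at once, with no loss depending on the depth of the
tree.

\begin{lemma}\label{lem:nested}
Let $\T$ be a finite tree with root $o$. For $v\in\T$ let $D_v$ be a domain and let
$\rho_v$ be a potential on $D_v$. Assume that $D_w\subseteq D_v$ whenever
$v\preceq w$, and write $\tau_v=\tau_{D_v}$. Then there is a nonnegative
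$u\in\HH_{D_o}$ with $\En(u)\le\sum_{v\in\T}\En(\rho_v)$ such that for every path
$o=v_0,v_1,\ldots,v_k$ leading away from the root and every $x\in\Omega$,
$$
\sum_{i=0}^{k-1}\E_x\rho_{v_i}\bigl(Z_{\tau_{v_{i+1}}}\bigr)\le u(x).
$$
\end{lemma}

\begin{proof}
We use induction on the size of $\T$, taking $u=0$ if $\T=\{o\}$. Otherwise let $w$
range over the children of $o$, and let $u_w\in\HH_{D_w}$ be the function obtained
for the subtree rooted at $w$. Write $\rho=\rho_o$ and define
$$
h_w(x)=\E_x\rho(Z_{\tau_w}),\qquad q_w=\rho-h_w,\qquad z_w=\max\{u_w-q_w,0\},\qquad
u=\rho+\max_wz_w .
$$
Then $q_w,z_w\in\HH_{D_w}$ and $0\le u\in\HH_{D_o}$. Also $u\ge h_w+u_w$ for every
$w$, which gives the required pointwise bound.

Since $Ph_w=h_w$ on $D_w$, we have $\En(h_w,z_w)=0$, that is,
$\En(\rho,z_w)=\En(q_w,z_w)$. Since $\rho$ is a potential and
$\max_wz_w\le\sum_wz_w$, we have $\En(\rho,\max_wz_w)\le\sum_w\En(\rho,z_w)$. Hence
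by~\eqref{eq:lattice},
$$
\En(u)\le\En(\rho)+\sum_w\bigl(2\En(q_w,z_w)+\En(z_w)\bigr)
=\En(\rho)+\sum_w\bigl(\En(q_w+z_w)-\En(q_w)\bigr).
$$
But $q_w+z_w=\max\{u_w,q_w\}$, so by~\eqref{eq:lattice} the summand indexed by $w$ is
at most $\En(u_w)$.
\end{proof}

The next two lemmas share the following setting. Let $b\ge2$ be an integer, and let
$\T$ be a finite tree with root $o$ in which every path leading away from the root
has at most $b$ vertices. We are given a pseudometric $\gamma$ on $\Omega$, and for
each $v\in\T$ a pseudometric $d_v$ and a function $G_v:\Omega\to\R$. We assume that
\begin{enumerate}
\item[(i)] $G_o=0$, and $G_w-G_v$ is $1$-Lipschitz with respect to $d_v$ whenever $w$
is a child of $v$;
\item[(ii)] for every $v$, we have $d_v\le\gamma$, and $G_v$ is $1$-Lipschitz with
respect to $\gamma$.
\end{enumerate}
Put $\Sigma=\sum_{v\in\T}\sA(d_v)$. We first treat a vertex $v$ that is chosen before
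the chain starts to move.

\begin{lemma}\label{lem:onesided}
For every domain $D$ there is $U\in\HH_D$ with $\En(U)\lesssim\Sigma+b^5\sB(\gamma)$
such that $\E_xG_v[0,\tau_D]\le U(x)$ for all $v\in\T$ and $x\in\Omega$.
\end{lemma}

\begin{proof}
Let $\varphi_v$ be the potential that Lemma~\ref{lem:majorant} provides for $D$ and
$d_v$. By~\eqref{eq:lattice} there is a potential $\Phi$ on $D$ with
$\Phi\ge(\sum_v\varphi_v^2)^{1/2}$ and $\En(\Phi)\le2\Sigma$. Define
$$
D_v=\{x\in D:\ \varphi_w(x)>\Phi(x)/b\text{ for some }w\succeq v\}.
$$
These domains are nested as in Lemma~\ref{lem:nested}, and $\varphi_v\le\Phi/b$ off
$D_v$. For a given $x$, at most $b^2$ vertices $w$ satisfy $\varphi_w(x)>\Phi(x)/b$.
Hence $x$ belongs to $D_v$ for at most $b^3$ vertices $v$.

Apply Lemma~\ref{lem:majorant} on the domain $D_v$, once to $d_v$ and once to $G_v$,
and call the resulting potentials $\rho_v$ and $\kappa_v$, respectively. Let $u$ be
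the function that Lemma~\ref{lem:nested} associates with $\{\rho_v\}$, so that
$\En(u)\le2\Sigma$. Let $\kappa=\max_v\kappa_v$. Each pair $\{x,y\}$ meets $D_v$ for
at most $2b^3$ vertices $v$, so by Lemma~\ref{lem:scalar} and (ii),
$$
\En(\kappa)\le\sum_v\En(\kappa_v)\le100b^3\sB(\gamma).
$$
Therefore $U=2b\kappa+u+\Phi$ satisfies the required energy bound.

Let $o=v_0,\ldots,v_k=v$ be the path to $v$, and let $t_i=\tau_{D_{v_i}}$. Thus
$t_k\le\cdots\le t_0\le\tau_D$. We have $G_v=\sum_{i<k}g_i$, where
$g_i=G_{v_{i+1}}-G_{v_i}$. Cutting the time interval at $t_{i+1}$ and $t_i$ and using
(i), we get
$$
g_i[0,\tau_D]\le G_{v_{i+1}}[0,t_{i+1}]+G_{v_i}[0,t_i]+d_{v_i}[t_{i+1},t_i]+d_{v_i}[t_i,\tau_D].
$$
By the strong Markov property,
$$
\E_xg_i[0,\tau_D]\le2\kappa(x)+\E_x\rho_{v_i}(Z_{t_{i+1}})+\E_x\varphi_{v_i}(Z_{t_i}).
$$
As $Z_{t_i}\notin D_{v_i}$, the last term is at most
$\E_x\Phi(Z_{t_i})/b\le\Phi(x)/b$. Summing over $i<k$ gives
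$\E_xG_v[0,\tau_D]\le U(x)$.
\end{proof}

Next we let $v$ depend on the whole path. The idea is that a relevant vertex can be
recognized at some intermediate time. From that time Lemma~\ref{lem:onesided} applies
forwards, and by reversibility also backwards.

\begin{lemma}\label{lem:twosided}
The pseudometric $d(x,y)=\max_{v\in\T}|G_v(x)-G_v(y)|$ satisfies
$$
\sA(d)\lesssim(\log b)^2\bigl(\Sigma+b^5\sB(\gamma)\bigr).
$$
\end{lemma}

\begin{proof}
Fix a domain $D$, write $\sN=\sN_D$, and take $U$ from Lemma~\ref{lem:onesided}. For
an excursion, put
$$
W=\max\Bigl\{\max_{0\le s\le\zeta}U(Z_s),\ \ b\max_{1\le s\le\zeta}\gamma(Z_{s-1},Z_s),\ \
\max_{v\in\T}d_v[0,\zeta]\Bigr\}.
$$
Since $U(Z_0)=0$, Lemma~\ref{lem:scalar} and~\eqref{eq:occupation} give
\begin{equation}\label{eq:W}
\sN[W^2]\le50\En(U)+b^2\sB(\gamma)+\Sigma\lesssim\Sigma+b^5\sB(\gamma).
\end{equation}

Fix $\lambda>0$ and let $r=\lceil2\log_2b\rceil$. Let $\mathcal G$ be the event that
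$U(Z_s)\le\lambda$ for $0\le s\le\tau_D$ and $\gamma(Z_{s-1},Z_s)\le\lambda$ for
$1\le s\le\tau_D$. We claim that for all $w\in\T$ and $x\in\Omega$,
\begin{equation}\label{eq:JN}
\Prob_x\bigl(\mathcal G\cap\{G_w[0,\tau_D]>3r\lambda\}\bigr)\le2^{-r}.
\end{equation}
This is the usual John--Nirenberg argument. Let $\theta_0=0$, and let $\theta_{j+1}$
be the first $s\in(\theta_j,\tau_D]$ with $G_w[\theta_j,s]>2\lambda$, or $\infty$ if
there is none. If $\theta_j<\infty$ and $U(Z_{\theta_j})\le\lambda$, then by
Lemma~\ref{lem:onesided} and Markov's inequality the conditional probability that
$\theta_{j+1}<\infty$ is at most $\frac12$. So
$\Prob_x(\mathcal G\cap\{\theta_r<\infty\})\le2^{-r}$. On
$\mathcal G\cap\{\theta_r=\infty\}$, the interval $[0,\tau_D]$ splits into at most $r$
consecutive intervals, on each of which $G_w$ oscillates by at most $3\lambda$. This
proves~\eqref{eq:JN}.

Consider an excursion with $W\le\lambda$ and $d[0,\zeta]>(6r+4)\lambda$, and choose
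$v$ with $G_v[0,\zeta]>(6r+4)\lambda$. Call a vertex $w$ {\em heavy} if
$d_w[0,\zeta]>3\lambda/b$. By (i), the vertices $w\prec v$ that are not heavy
contribute at most $3\lambda$ in total to $G_v[0,\zeta]$. Hence some $w\prec v$ is
heavy, and the deepest such $w$ satisfies
$G_v[0,\zeta]\le G_w[0,\zeta]+d_w[0,\zeta]+3\lambda$. Thus $w$ is heavy and
$G_w[0,\zeta]>6r\lambda$. Define
$$
\sigma_w=\min\{s:d_w[0,s]>\lambda/b\},\qquad\sigma_w'=\max\{s:d_w[s,\zeta]>\lambda/b\}.
$$
Each step has $d_w$-length at most $\lambda/b$, so $d_w[0,\sigma_w]\le2\lambda/b$.
Since $w$ is heavy, it follows that $d_w[\sigma_w,\zeta]>\lambda/b$, that is,
$\sigma_w\le\sigma_w'$. Consequently
$$
G_w[\sigma_w,\zeta]>3r\lambda\qquad\text{or}\qquad G_w[0,\sigma_w']>3r\lambda .
$$
Reversal of the path interchanges these two alternatives and preserves $W$. For a
fixed $w$, the time $\sigma_w\ge1$ is a stopping time, and it exists exactly when
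$d_w[0,\zeta]>\lambda/b$. Applying~\eqref{eq:JN} at time $\sigma_w$ and summing over
$w$, we conclude that
$$
\sN\bigl[d[0,\zeta]>(6r+4)\lambda\bigr]\le\sN[W>\lambda]
+2^{1-r}\sum_{w\in\T}\sN\bigl[d_w[0,\zeta]>\lambda/b\bigr].
$$
Multiplying by $2\lambda$ and integrating over $\lambda>0$ gives
$\sN[d[0,\zeta]^2]\le(6r+4)^2(\sN[W^2]+2^{1-r}b^2\Sigma)$. Since $2^r\ge b^2$, the
lemma follows from~\eqref{eq:W}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:markov}]
Fix an integer $b\ge2$ and let $\Lambda=C_0(\log b)^2\ge2$, where $C_0$ is a
sufficiently large universal constant. Let $k\ge0$, and let $a\in V$ be a word whose
length $|a|$ is divisible by $b^k$. The {\em $k$-block} with top $a$ is the set
$Q=\{v\succeq a:|v|<|a|+b^k\}$, and we write $a=a_Q$. For each $k$, the family
$\mathcal Q_k$ of $k$-blocks is a partition of $V$. For a finitely supported
$y\in\R^V$ define
\begin{equation}\label{eq:norm}
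|y|_Q=\max_{c\in Q}\Bigl|\sum_{a_Q\preceq v\preceq c}y_v\Bigr|,\qquad
\|y\|^2=\sum_{k=0}^\infty\Lambda^{-k}\sum_{Q\in\mathcal Q_k}|y|_Q^2 .
\end{equation}
The term $k=0$ is the square of the $\ell_2$ norm, and
$\|e_v\|^2=\sum_k\Lambda^{-k}\le2$. So $\|\cdot\|$ is a norm. Let $X$ be the
completion.

\medskip\noindent{\em The space $X$ has Markov type $2$.}
By density it suffices to consider functions $f:\Omega\to X$ whose values are
finitely supported. Put $d_Q(x,x')=|f(x)-f(x')|_Q$, and
$$
\sA_k=\sum_{Q\in\mathcal Q_k}\sA(d_Q),\qquad\sB_k=\sum_{Q\in\mathcal Q_k}\sB(d_Q).
$$
These sums have finitely many nonzero terms. By Lemma~\ref{lem:scalar},
$\sA_0\le25\sB_0$.

Let $k\ge1$ and $Q\in\mathcal Q_k$. The $(k-1)$-blocks $R\subseteq Q$ form a finite
tree $\T$ with $b$ levels, in which $R'$ is a child of $R$ if the parent of $a_{R'}$
lies in $R$. Set
$$
G_R(x)=\sum_{a_Q\preceq v\prec a_R}f(x)_v .
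$$
Then the $d_R$ and $G_R$ satisfy (i) and (ii) with $\gamma=2d_Q$. Moreover, with $d$
as in Lemma~\ref{lem:twosided}, we have $d_Q\le d+\max_Rd_R$, and so
$\sA(d_Q)\le2\sA(d)+2\sum_R\sA(d_R)$. Apply Lemma~\ref{lem:twosided} and sum over $Q$.
If $C_0$ is large enough, we get
$$
\sA_k\le\frac\Lambda2\bigl(\sA_{k-1}+b^5\sB_k\bigr).
$$
Hence for every $K$,
$$
\sum_{k=0}^K\Lambda^{-k}\sA_k\le25\sB_0+\frac12\sum_{k=0}^{K}\Lambda^{-k}\sA_k
+\frac{\Lambda b^5}2\sum_{k=1}^K\Lambda^{-k}\sB_k .
$$
Move the middle term to the left, note that $\Lambda b^5\ge50$, and let $K\to\infty$.
For the pseudometric $d_f(x,x')=\|f(x)-f(x')\|$ this yields
\begin{equation}\label{eq:AB}
\sA(d_f)\le\sum_{k=0}^\infty\Lambda^{-k}\sA_k\le\Lambda b^5\sum_{k=0}^\infty\Lambda^{-k}\sB_k
=\Lambda b^5\sB(d_f).
\end{equation}

Inequality~\eqref{eq:AB} holds for every finite reversible chain. Given a stationary
reversible chain $\{Z_s\}$ and $t\ge1$, apply it to the chain $\{(Z_s,\beta_s)\}$,
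where the $\beta_s\in\{0,1\}$ are i.i.d., independent of $\{Z_s\}$, and equal to $1$
with probability $q=1/(t+1)$. Let $f$ ignore the second coordinate, and take the
domain $D=\{\beta=0\}$. The event $\{\beta_0=1,\ \beta_1=\cdots=\beta_t=0\}$ has
probability $q(1-q)^t\ge\frac1{6t}$, is independent of $\{Z_s\}$, and forces
$\zeta>t$. Therefore
$$
\E\max_{s\le t}\|f(Z_s)-f(Z_0)\|^2\le6\Lambda b^5\,t\,\E\|f(Z_1)-f(Z_0)\|^2 .
$$

\medskip\noindent{\em For large $b$, the space $X$ fails martingale type $p$.}
Let $y_v=e_{(v,1)}-e_{(v,-1)}$, so that $\|y_v\|\le2\sqrt2$, and let $n=b^k-1$. The
vector $\sum_{j=1}^n\e_jy_{\e|j-1}$ has coordinate $0$ at the root and coordinate $1$
at each of $\e|1,\ldots,\e|n$. These vertices lie in the $k$-block that contains the
root, so the vector has norm at least $\Lambda^{-k/2}n$. Thus~\eqref{eq:mtype} would
give $(b^k-1)^{1-1/p}\le2\sqrt2\,T\Lambda^{k/2}$ for all $k$, and hence
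$$
b^{1-1/p}\le\sqrt\Lambda=\sqrt{C_0}\log b .
$$
This is false if $b$ is large enough in terms of $p$.
\end{proof}

\section{Proof of Theorem~\ref{thm:rad}}

We use a norm like~\eqref{eq:norm}, but arrange the blocks in a pattern of large girth
in place of a rooted tree. The relevant functionals will now be determined by two
blocks rather than one. This does no harm to Rademacher sums, but it allows a
reversible walk to escape quickly.

Fix $p\in(1,2]$, and let $b$ be a large multiple of $20$. Given $K\in\mathbb N$, put
$t=(b/20)^K$ and $N=4\cdot9^Kt^2$. We define finite groups
$\Gamma_0\subseteq\cdots\subseteq\Gamma_K=\Gamma$, starting from the two-element
group $\Gamma_0$. Given $\Gamma_{k-1}$, form its free product with $N$ two-element
groups, and let $S_k$ be the set of generators of these $N$ groups. A free product of
finite groups is residually finite. So it has a finite quotient $\Gamma_k$ in which
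the expressions
\begin{equation}\label{eq:words}
a_0s_1a_1\cdots s_ja_j\qquad(0\le j\le b+t,\quad a_i\in\Gamma_{k-1},\quad
s_1,\ldots,s_j\in S_k\text{ distinct})
\end{equation}
represent distinct elements. In this section a {\em $k$-block} is a left coset of
$\Gamma_k$ in $\Gamma$.

For $g,h$ in a common $k$-block we define a vector
$\phi_k(g,h)\in\Z^{\Gamma/\Gamma_0}$. Order each $0$-block $Q=\{g,h\}$ arbitrarily,
and set $\phi_0(g,h)=-\phi_0(h,g)=e_Q$ and $\phi_0(g,g)=\phi_0(h,h)=0$. For $k\ge1$,
suppose that $g^{-1}h$ has the form~\eqref{eq:words} with $j<b$. Then put $g_0=g$,
$h_i=g_ia_i$, $g_{i+1}=h_is_{i+1}$, and
\begin{equation}\label{eq:phi}
\phi_k(g,h)=\sum_{i=0}^j\phi_{k-1}(g_i,h_i).
\end{equation}
If $g^{-1}h$ has no such form, put $\phi_k(g,h)=0$. Note that $\phi_k(g,g)=0$.
Uniqueness in~\eqref{eq:words} has two consequences.
\begin{enumerate}
\item[(a)] The blocks $R_i=g_i\Gamma_{k-1}$ are distinct. By induction, $\phi_k(g,h)$
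has at most $b^k$ nonzero coordinates. They all equal $\pm1$ and are indexed by
$0$-blocks contained in $g\Gamma_k$.
\item[(b)] For $i<i'$, the pair $(h_i,g_{i'})$ is the only pair $(x,y)\in R_i\times R_{i'}$
for which $x^{-1}y$ has the form~\eqref{eq:words} with trivial first and last
factors. So $\sum_{i<l<i'}\phi_{k-1}(g_l,h_l)=\phi_k(h_i,g_{i'})$ depends only on
$(R_i,R_{i'})$.
\end{enumerate}
For $y\in\mathbb C^{\Gamma/\Gamma_0}$ and a $k$-block $Q$, let
$$
|y|_Q=\max_{g,h\in Q}|\langle\phi_k(g,h),y\rangle|,\qquad
\|y\|_{F_K}^2=\sum_{k=0}^KL^{-k}\sum_{Q\in\Gamma/\Gamma_k}|y|_Q^2,
$$
where $L\ge2$ is a sufficiently large universal constant. This defines a normed space
$F_K$. By (a), its coordinate vectors have norm at most $\sqrt2$.

\begin{lemma}\label{lem:type2}
The Rademacher type $2$ constant of $F_K$ is at most $\sqrt{L\log b}$.
\end{lemma}

\begin{proof}
Let $S=\sum_i\e_iy_i$, fix a $k$-block $Q$ with $k\ge1$, and let $R$ range over the
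$(k-1)$-blocks in $Q$. Put $\sigma_R^2=\E|S|_R^2$ and $\sigma^2=\sum_R\sigma_R^2$.
Call $R$ heavy if $\sigma_R>\sigma/b^2$, and light otherwise. There are at most $b^4$
heavy blocks. By Kahane's inequality (see~\cite{LT91}),
$$
\E\max_{R\text{ light}}|S|_R^2\le\Bigl(\sum_{R\text{ light}}\E|S|_R^4\Bigr)^{1/2}
\lesssim\Bigl(\sum_{R\text{ light}}\sigma_R^4\Bigr)^{1/2}\le\frac{\sigma^2}{b^2}.
$$
Cut the sum~\eqref{eq:phi} at its first and last heavy blocks, if it has any. By (b),
$$
|S|_Q\le b\max_{R\text{ light}}|S|_R+2\max_R|S|_R+\max_{\psi\in\mathcal F}|\langle\psi,S\rangle|,
$$
where $\mathcal F$ is a nonrandom set of at most $b^8$ vectors of the form
$\phi_k(g,h)$ with $g,h\in Q$, and an empty maximum is $0$. By the subgaussian tail
bound for scalar Rademacher sums, the last maximum has second moment
$\lesssim(\log b)\sum_i|y_i|_Q^2$. So, for $L$ large enough,
$$
\E|S|_Q^2\le\frac L2\Bigl(\sum_R\E|S|_R^2+(\log b)\sum_i|y_i|_Q^2\Bigr).
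$$
For a $0$-block we have $\E|S|_Q^2=\sum_i|y_i|_Q^2$. Multiplying by $L^{-k}$ and
summing over all $k$ and $Q$ gives
$\E\|S\|_{F_K}^2\le\frac12\E\|S\|_{F_K}^2+\frac L2(\log b)\sum_i\|y_i\|_{F_K}^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rad}]
Let $\theta=1-1/p$, and let $Y_K=[F_K,\ell_2(\Gamma/\Gamma_0)]_\theta$ be the complex
interpolation space (see~\cite{BL76}). By interpolation, $Y_K$ has type $2$ constant
at most $\sqrt{L\log b}$, its coordinate vectors have norm at most $\sqrt2$, and, by
(a),
\begin{equation}\label{eq:functional}
|\langle\phi_K(g,h),y\rangle|\le(Lb^\theta)^{K/2}\|y\|_{Y_K}.
\end{equation}
The map $(x,y)\mapsto(x+y,x-y)$ has norm $1$ from $\ell_1^2(F_K)$ to
$\ell_\infty^2(F_K)$, and norm $\sqrt2$ on $\ell_2^2(\ell_2)$. Interpolating, we see
that unit vectors of $Y_K$ satisfy
$\|x+y\|^{2/\theta}+\|x-y\|^{2/\theta}\le2^{2/\theta}$. So the spaces $Y_K$ have a
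common modulus of convexity, and by Day's theorem~\cite{Day41} their $\ell_2$-sum $Y$
is uniformly convex. It also has type $2$. Suppose that $Y$
satisfies~\eqref{eq:markov}.

Fix $K$. Let $\{\ell_j\}_{j\in\Z}$ be i.i.d.\ positive integers with
$\Prob(\ell_j>k)=b^{-k}$. Given these, choose the $s_j$ independently and uniformly
from $S_{\min\{\ell_j,K\}}$. Let $c_j,c_j'\in\Gamma_0$ and $Z_0\in\Gamma$ be uniform
and independent of each other and of everything else. Define
$$
Z_j=Z_{j-1}c_js_jc_j',\qquad\xi_j=\phi_0(Z_{j-1},Z_{j-1}c_j)+\phi_0(Z_jc_j',Z_j).
$$
This is a symmetric random walk, and the label $\xi_j$ changes sign when the step is
reversed. To apply~\eqref{eq:markov} we lift the walk as in~\cite{OAI26}. On
$\Gamma\times[m]^{\Gamma/\Gamma_0}$, move from $(Z_{j-1},z)$ to $(Z_j,z+\xi_j)$,
staying put if this would leave the grid. The lifted chain has a symmetric transition
matrix. When it starts from the uniform distribution, the probability that one of its
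first $t$ moves is blocked tends to $0$ as $m\to\infty$. Applying~\eqref{eq:markov}
to the second coordinate therefore gives
\begin{equation}\label{eq:upper}
\E\Bigl\|\sum_{j=1}^t\xi_j\Bigr\|_{Y_K}\le2\sqrt2\,Mt^{1/p}.
\end{equation}

For a lower bound, put $g_0=Z_0$ and $h_t=Z_t$, and for the remaining
$0\le i\le t$ put $g_i=Z_ic_i'$ and $h_i=Z_ic_{i+1}$. Then $g_i=h_{i-1}s_i$ and
$\sum_{j=1}^t\xi_j=\sum_{i=0}^t\phi_0(g_i,h_i)$. Each event $\{g_i\ne h_i\}$ has
probability $\frac12$ and is independent of $\{(\ell_j,s_j)\}_j$. Let $\mathcal G$ be
the event that $\ell_1,\ldots,\ell_t\le K$ and that $s_1,\ldots,s_t$ are distinct. Its
complement has probability at most $tb^{-K}+t^2/N\le\frac349^{-K}$.

Call an index $i$ {\em good} if for each $1\le k\le K$, and for each of the two
sequences $\ell_{i+1},\ell_{i+2},\ldots$ and $\ell_i,\ell_{i-1},\ldots$, the value $k$
occurs fewer than $b/2$ times before the first value exceeding $k$. Along the
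subsequence of terms that are at least $k$, the indicators of exceeding $k$ are
i.i.d.\ with mean $1/b$, and these indicator sequences are independent for different
$k$. So the $2K$ conditions are independent, and each has probability
$1-(1-1/b)^{b/2}\ge\frac13$. Thus $i$ is good with probability at least $9^{-K}$.

Assume that $\mathcal G$ holds. The $0$-blocks $g_i\Gamma_0$ are then distinct, as one
sees by applying uniqueness in~\eqref{eq:words} at the highest level that occurs
between two indices. Now expand $\phi_K(Z_0,Z_t)$ recursively. At level $k$, each term
corresponds to a maximal stretch of the path all of whose steps have $\ell_j\le k$. If
fewer than $b$ of these steps have $\ell_j=k$, then~\eqref{eq:phi} cuts the stretch at
exactly those steps. Otherwise the term vanishes, again by uniqueness
in~\eqref{eq:words}. Hence $\phi_K(Z_0,Z_t)=\sum_{i\in I}\phi_0(g_i,h_i)$ for a set $I$
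that contains every good index, and so
$$
\Bigl\langle\phi_K(Z_0,Z_t),\sum_{j=1}^t\xi_j\Bigr\rangle\ge\#\{0\le i\le t:\ i\text{ is good and }g_i\ne h_i\}.
$$
The integral of the right-hand side over $\mathcal G$ is at least $\frac189^{-K}t$.
By~\eqref{eq:functional} and~\eqref{eq:upper},
$$
\tfrac189^{-K}t\le2\sqrt2\,M(Lb^\theta)^{K/2}t^{1/p}.
$$
Taking $K$-th roots and letting $K\to\infty$ gives
$(b/20)^\theta\le9\sqrt L\,b^{\theta/2}$. This is false if $b$ is large enough in
terms of $p$.
\end{proof}

\begin{remark}
In every metric space, adaptive Enflo type $p$ implies Enflo type $p$ with the same
constant. To see this, compose a function on $\{-1,1\}^n$ with the map
$x\mapsto\bigl((-1)^{\sum_{|v|=j-1}x_v}\bigr)_{j=1}^n$ and let $m\to\infty$. Hadamard
spaces have adaptive Enflo type $2$ with constant $1$, because their quadrilateral
inequality gives~\eqref{eq:onestep} with $\D_f$ in place of $\D^\Psi$ and $T=1$. Some
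Hadamard spaces have no nontrivial Markov type (see~\cite{Nao14}). So adaptive Enflo
type implies Markov type for Banach spaces, but not for general metric spaces.
\end{remark}

\begin{remark}
Unlike scaled Enflo type, inequality~\eqref{eq:adaptive} contains no scaling factor,
so it also applies to H\"older embeddings. Suppose that $X$ is a Banach space and that
$(X,\|x-y\|^\eta)$ admits a bi-Lipschitz embedding into a $p$-uniformly smooth space,
where $1/p<\eta\le1$. Then $X$ has adaptive Enflo type $\eta p$. By
Theorem~\ref{thm:char}, it has an equivalent $\eta p$-uniformly smooth norm.
\end{remark}

\begin{remark}
Let $X$ be one of the spaces of Theorem~\ref{thm:markov}. By Ball's extension
theorem~\cite{Ball92}, every Lipschitz map from a subset of $X$ to a Hilbert space
extends to $X$, with the Lipschitz constant multiplied by a factor that depends only
on $X$. So this isomorphic form of Kirszbraun's theorem also implies no prescribed
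power type of smoothness for the source space.
\end{remark}

\end{document}
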